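\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathbb U}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\LF}{L(\mathbb F_\infty)}
\title{Operator algebras of the master field on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the algebras generated by the holonomies of the master field, the high-dimensional limit of two-dimensional Yang--Mills theory. We prove Singer's conjecture that the von Neumann algebra is a factor, for every closed orientable surface and every area. In every genus other than one, we identify it as a free group factor. The $C^*$-algebra carries more information. On a sphere of area less than $\pi^2$ it is isomorphic to that of the plane. On a sphere of area greater than $\pi^2$, and in positive genus, its $K$-theory is that of the surface. The Douglas--Kazakov phase transition is thus a change of isomorphism class. The proofs for the sphere rest on a construction of the master field, valid in both phases, from a free stochastic differential equation with explicit drift.
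\end{abstract}

\section{Introduction}
The master field is the limit, as $N\to\infty$, of the normalized traces of loop holonomies under the Yang--Mills measure on a surface with structure group $U(N)$. Singer \cite{Si} proposed that this limit exists, and that it should be understood as a connection whose structure group is the unitary group of a factor of type $\mathrm{II}_1$. Existence was proved for the plane by Anshelevich \& Sengupta \cite{AS} and L\'evy \cite{L2}, for the sphere by Dahlqvist \& Norris \cite{DN}, for the torus by Dahlqvist \& Lemoine \cite{DL}, and in higher genus by Dahlqvist \cite{D}. Dahlqvist and Norris also constructed the holonomy algebra of the sphere, and left Singer's factor conjecture open.

On the plane, the master field is built from free unitary Brownian motion. No such description has been available on the sphere, where the field is known through a variational problem and the Makeenko--Migdal equations. The sphere is also the surface which has a phase transition, found by Douglas and Kazakov \cite{DK}, at area $T=\pi^2$. For $T>\pi^2$, the spectrum of the holonomy of a growing loop spreads over the whole circle and later tears open again, through singularities analysed by Liechty \& Wang \cite{LW}. The transport methods which identify the algebras of matrix models, due to Guionnet \& Shlyakhtenko \cite{GS} and developed in \cite{DGS,J}, assume a small or convex interaction and do not cover this situation.

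Theorem \ref{factor} below proves Singer's conjecture on all closed orientable surfaces. It shows further that, except possibly on the torus, the factor is $\LF$. Theorem \ref{kth} shows that the $C^*$-algebra determines the genus and, on the sphere, distinguishes the two phases. Theorem \ref{constr} constructs the master field on the sphere within free probability.

There are three main points in the argument for the sphere. First, Hamilton's matrix Harnack inequality \cite{H} shows that the drift of the Brownian loop in $U(N)$ is, up to a linear term, a monotone function of the eigenvalues. This compactness allows us to pass to a free stochastic differential equation without any asymptotics for the heat kernel. Second, the limit equation has a strong solution until the spectrum tears open. We cross that singularity by a change of frame, driven in part by noise which the equation itself does not use, in which the equation becomes linear. Third, the loop is an amalgamated free product of its two halves. The amalgam is the algebra of functions on the spectrum of the equatorial holonomy, and for $T>\pi^2$ this spectrum is a circle.

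Several ideas come from earlier work. The description of planar holonomies by stochastic equations is due to Gross, King \& Sengupta \cite{GKS} and Driver \cite{Dr}, and in free form to \cite{AS}. The complex Burgers equation for the eigenvalues appears in Gross \& Matytsin \cite{GM}, and our parametrization of its solution is modelled on Biane's \cite{B}. Free equations for Hermitian bridges and for time reversals were studied by Guionnet \cite{G} and Dabrowski \cite{Da}. In genus at least two, the identification of the factor uses a recent theorem of Shlyakhtenko \cite{Sh}.

Section \ref{setting} states the results and outlines the proofs. Section \ref{marg} analyses the spectrum of a simple loop. Section \ref{limit} derives the free equation, and Section \ref{alg} determines the algebras of the sphere. Section \ref{genus} treats positive genus. Two cases are not settled here: the isomorphism class of the factor for the torus, and the $K$-theory for the sphere of area exactly $\pi^2$.

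\section{Setting and statement of the main results}\label{setting}
We define the holonomy algebras and recall what is known about simple loops on the sphere. We then state the results, and reduce the case of the sphere to four propositions.

\subsection{The holonomy algebras}
Let $\Sigma$ be the plane, or a closed orientable surface of constant curvature, genus $g$ and area $T$. Give $U(N)$ the metric $\langle X,Y\rangle=N\Tr(XY^*)$ and set $\tr=N^{-1}\Tr$. Let $H^N$ be the Yang--Mills holonomy field, with the convention $H^N_{\gamma_1\gamma_2}=H^N_{\gamma_2}H^N_{\gamma_1}$. By the works cited above, for every loop $l$ of finite length,
\begin{equation}\label{conv}
\tr H^N_l\to\Phi_\Sigma(l)\quad\text{in probability},
\end{equation}
and $\Phi_\Sigma$ is continuous for convergence in length. For $g\ge1$, $\Phi_\Sigma(l)$ vanishes unless $l$ is contractible, and is then the planar master field of the lift of $l$ to the universal cover.

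Fix a base point $o$. The Gelfand--Naimark--Segal construction gives unitaries $H_l$, indexed by loops at $o$, and a trace $\tau$ with $\tau(H_l)=\Phi_\Sigma(l)$. Write $A_\Sigma$ and $M_\Sigma$ for the $C^*$-algebra and the von Neumann algebra which they generate. The trace is faithful, and the isomorphism classes do not depend on $o$. Write $\cS$ for the $C^*$-algebra of a countably infinite free semicircular family. Its weak closure is $\LF$. Free products of $C^*$-algebras are always reduced.

\subsection{Simple loops on the sphere}\label{simple}
Let $\Sigma$ be the sphere, with $o$ at the south pole. Label the parallels by the area $t$ of the cap below them, and the meridians by $y\in[0,1]$, so that the area element is $dt\,dy$. Consider the loop which goes up the meridian $0$, along the parallel $t$ and down the meridian $y$. Write $h^N(t,y)$ and $h(t,y)$ for its holonomies, and set
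$$x^N_t=h^N(t,1),\qquad x_t=h(t,1),\qquad M_t=W^*(h(s,y):s\le t,\ y\in[0,1]).$$
Then $x^N$ is the Brownian loop in $U(N)$, and $x$ is the free unitary Brownian loop of \cite{DN}. We regard functions on the unit circle $\U$ as periodic functions of the angle $\theta$, and write $\nu_t$ for the spectral measure of $x_t$.

We use the following facts from \cite[Sections 2, 3.3 and 6.2]{DN}. For $T\le\pi^2$, $\nu_t$ is the semicircle law of variance $t(T-t)/T$ in the variable $\theta$. For $T>\pi^2$, there are $0<\alpha<\beta$ and an even continuous probability density $\rho$, equal to $1$ on $[0,\alpha]$ and to $0$ on $[\beta,\infty)$, such that, for $n\ge1$,
\begin{equation}\label{mom}
\tau(x_t^n)=\mu_n(t)+\mu_n(T-t),\qquad
\mu_n(t)=\frac1{n\pi}\int_\alpha^\beta e^{n(t-T/2)s}\sin(n\pi\rho(s))\,ds .
\end{equation}
For $s\in(\alpha,\beta)$, the density and its Stieltjes transform $G$ satisfy
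\begin{equation}\label{rho}
\rho'(s)=-\frac{P(s^2)}{\sqrt{(s^2-\alpha^2)(\beta^2-s^2)}},\qquad G(s\pm i0)=\frac{Ts}2\mp i\pi\rho(s),
\end{equation}
where $P$ is an affine function, positive on $[\alpha^2,\beta^2]$.

We now define a drift $b$. For $T>\pi^2$, it is the Fourier series
\begin{equation}\label{bsuper}
b_t(\theta)=-2\sum_{n\ge1}\mu_n(t)\sin n\theta ,
\end{equation}
which we shall see converges in $L^2$. For $T\le\pi^2$, it is given on the support of $\nu_t$ by
\begin{equation}\label{bgap}
b_t(\theta)=-\frac\theta{T-t}-\int k(\theta-\phi)\,\nu_t(d\phi),\qquad k(u)=\frac12\cot\frac u2-\frac1u .
\end{equation}

\subsection{Main results}
\begin{thm}\label{factor}
For every closed orientable surface $\Sigma$, of any area, $M_\Sigma$ is a factor of type $\mathrm{II}_1$, and $A_\Sigma$ is simple with a unique trace. If $g\ne1$, then $M_\Sigma\cong\LF$.
\end{thm}

\begin{thm}\label{kth}
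If $\Sigma$ is the plane, or a sphere of area $T<\pi^2$, then
$$A_\Sigma\cong\cS,\qquad K_0(A_\Sigma)\cong\Z,\qquad K_1(A_\Sigma)=0.$$
If $\Sigma$ is a sphere of area $T>\pi^2$, or if $g\ge1$, then
$$K_0(A_\Sigma)\cong\Z^2,\qquad K_1(A_\Sigma)\cong\Z^{2g}.$$
\end{thm}

By a \emph{free Brownian sheet} we mean a semicircular family $W(t,y)\in M_t$, with covariance $(t\wedge t')(y\wedge y')$, whose increments after any time $t$ are free from $M_t$. Given such a sheet, set
$$S_t=W(t,1),\qquad W^\perp(t,y)=W(t,y)-yS_t .$$

\begin{thm}\label{constr}
For the sphere of any area $T$, there is a free Brownian sheet such that, for $t<T$,
\begin{equation}\label{sde}
dh(t,y)=h(t,y)\Big(i\,dW(t,y)+y\big(ib_t(x_t)-\tfrac12\big)dt\Big),\qquad h(0,y)=1.
\end{equation}
Moreover:
\begin{enumerate}
\item[\rm(a)] on $[0,T/2]$, $x$ is the unique unitary solution of \eqref{sde} with $y=1$, and it lies in $C^*(S)$;
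\item[\rm(b)] the families $(x_t)_{t\le T/2}$ and $(x_{T-t})_{t\le T/2}$ have the same law, and are free with amalgamation over $W^*(x_{T/2})$;
\item[\rm(c)] $W^\perp$ is free from $x$, and the unitaries $h(t,y)$ generate $A_\Sigma$.
\end{enumerate}
\end{thm}

Here $b$ is the version given by Proposition \ref{P1}(b). The theorem is a construction of the master field. One solves an equation on $[0,T/2]$, doubles the result over its final value, adjoins the free noise $W^\perp$, and solves the linear equation \eqref{sde} for $y<1$.

\subsection{Free stochastic calculus}\label{calc}
Let $S^1,\dots,S^d$ be a free Brownian motion for the filtration $(M_t)$. We use the following results of Biane and Speicher \cite{BS}, for adapted integrands. First,
$$\Big\|\int\sum_ja_j\,dS^1\,a_j'\Big\|\le2\sqrt2\,\Big(\int\Big(\sum_j\|a_j\|\|a_j'\|\Big)^2dt\Big)^{1/2}.$$
Hence integrals of norm-continuous integrands are norm limits of Riemann sums. Also, linear equations have unique solutions, which lie in the $C^*$-algebra generated by their data, by Picard iteration. Second, It\^o's formula holds with $dS^i\,a\,dS^j=\delta_{ij}\tau(a)\,dt$. Conversely, by the free L\'evy theorem \cite[Theorem 6.2]{BCG}, self-adjoint stochastic integrals with locally bounded integrands which obey this rule form a free Brownian motion for $(M_t)$.

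For a smooth periodic function $f$, set
$$\cL_tf(\theta)=b_t(\theta)f'(\theta)+\int\frac{f(\phi)-f(\theta)-f'(\theta)\sin(\phi-\theta)}{4\sin^2((\phi-\theta)/2)}\,\nu_t(d\phi).$$
If $x$ satisfies \eqref{sde} with $y=1$, then
\begin{equation}\label{ito}
df(x_t)=\frac{e^{i(\theta-\phi)/2}(f(\theta)-f(\phi))}{2\sin((\theta-\phi)/2)}\#dS_t+\cL_tf(x_t)\,dt .
\end{equation}
The notation $\#$ means that functions of $\theta$ act on the left, and functions of $\phi$ on the right, as functions of $x_t$. To check \eqref{ito}, take $f=e^{in\theta}$ with $n\ge1$. Then both the product rule and $\cL_t$ give the drift
\begin{equation}\label{itomon}
inb_t(x_t)x_t^n-\frac n2x_t^n-\sum_{j=1}^{n-1}(n-j)\tau(x_t^j)x_t^{n-j}.
\end{equation}
The general case follows by taking adjoints and Fourier series.

\subsection{Outline of the main argument}
In this subsection $\Sigma$ is the sphere. For $T>\pi^2$, let $r:(0,1)\to(\alpha,\beta)$ be the inverse of $\rho$. We shall see that the spectrum of $x_t$ closes up at the time $t_c=\int_0^12\,du/r(u)$, and that $t_c<T/2$. Set
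$$t_*=T\ \text{ if }T<\pi^2,\qquad t_*=T/2\ \text{ if }T=\pi^2,\qquad t_*=T-t_c\ \text{ if }T>\pi^2.$$
The first step, carried out in Section \ref{marg}, concerns one loop at a time.

\begin{prop}\label{P1}
\begin{enumerate}
\item[\rm(a)] The measure $\nu_t$ is carried by $\{|\theta|\le2\sqrt t\}$. It has a density $p_t$, bounded locally uniformly in $t\in(0,T)$. For smooth $f$ and almost all $t$,
$$\frac d{dt}\langle f,\nu_t\rangle=\langle\cL_tf,\nu_t\rangle,\qquad\langle b_t,\nu_t\rangle=0.$$
\item[\rm(b)] After a modification off the support of $\nu_t$, the function $b$ and all its $\theta$-derivatives are continuous for $t\in[0,T)\setminus\{t_*\}$, and $\sup|b_t|$ is locally integrable on $[0,T)$.
\item[\rm(c)] For $t\in(t_*,T)$, the support of $\nu_t$ is an interval $[-\theta_t,\theta_t]$ on which \eqref{bgap} holds, and $\pi-\theta_t\ge c(t-t_*)^2$ for a constant $c>0$.
\item[\rm(d)] For $T>\pi^2$ and $t\in(t_c,t_*)$, the density $p$ is positive, and it is continuous together with all its $\theta$-derivatives.
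\end{enumerate}
\end{prop}

In Section \ref{limit} we pass to the limit in the matrix equations.

\begin{prop}\label{P2}
There is a free Brownian sheet for which \eqref{sde} and Theorem \ref{constr}(c) hold. The increments of $S$ on any interval lie in the $C^*$-algebra generated by $x$ on that interval, and $A_\Sigma=C^*(x)*C^*(W^\perp)$, where $C^*(W^\perp)\cong\cS$.
\end{prop}

The last two steps are taken in Section \ref{alg}. Set $S'_t=2W^\perp(t,1/2)$, so that $(S,S')$ is a two-dimensional free Brownian motion.

\begin{prop}\label{P3}
For $t\le t_*$ with $t<T$, we have $C^*(x_r:r\le t)=C^*(S_r:r\le t)$. Moreover, there is a two-dimensional free Brownian motion $(V,V')$ for $(M_t)$ such that, for all $s\le T/2$,
$$W^*(x_t,\,S'_t-S'_s:s\le t<T)=W^*(x_s,\,V_t-V_s,\,V'_t-V'_s:s\le t<T).$$
\end{prop}

\begin{prop}\label{P4}
Let $T>\pi^2$, and set $A_-=C^*(x_t:t\le T/2)$ and $A_+=C^*(x_t:t\ge T/2)$. Then $C^*(x_{T/2})=C(\U)$, and the trace-preserving conditional expectation onto $W^*(x_{T/2})$ maps $A_-$ and $A_+$ into $C(\U)$.
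\end{prop}

\section{The spectrum of a simple loop}\label{marg}
Write
$$\cH p(\theta)=\mathrm{PV}\int\frac12\cot\Big(\frac{\theta-\phi}2\Big)p(\phi)\,d\phi .$$
On symmetrizing the double integral, we get $\langle\cL_tf,\nu_t\rangle=\langle f'v_t,\nu_t\rangle$, where
$$v_t=b_t+\cH p_t .$$
So the differential equation in Proposition \ref{P1}(a) is the continuity equation $\partial_tp+\partial_\theta(pv)=0$.

\subsection{A conformal parametrization}
Let $T>\pi^2$. Since $\rho=\int_0^11_{(-r(u),r(u))}\,du$, we have $\int_0^1r\,du=1/2$ and
$$G(z)=\int_0^1\Log\frac{z+r(u)}{z-r(u)}\,du .$$
For $z=\xi+i\eta$ with $\xi>0$, set
$$\lambda(\xi,\eta)=\frac{\operatorname{Re}G(z)}\xi=\int_0^1\frac1{2\xi}\log\Big(1+\frac{4\xi r}{(\xi-r)^2+\eta^2}\Big)du .$$
This extends continuously to $\xi=0$, with $\lambda(0,\eta)=\int_0^12r(r^2+\eta^2)^{-1}du$. The function $\lambda$ is even in $\eta$, has negative derivative in $\eta>0$, and vanishes at infinity. On the real axis, it has positive derivative on $(0,\alpha)$, equals $T/2$ on $[\alpha,\beta]$ by \eqref{rho}, and has negative derivative on $(\beta,\infty)$. In particular $t_c=\lambda(0,0)<T/2$. Also $t_c\ge4$, by Jensen's inequality.

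Fix $t\in(0,T/2)\setminus\{t_c\}$. The set $\Delta_t=\{\xi>0,\ \lambda>t\}$ is a Jordan domain containing $[\alpha,\beta]$, with piecewise analytic boundary. If $t>t_c$, its closure lies in $\{\xi>0\}$. If $t<t_c$, its boundary contains the segment $i[-\eta_t,\eta_t]$, where $\lambda(0,\eta_t)=t$. Set
$$F_t(z)=tz-G(z),\qquad w_t=e^{F_t}.$$
The jump of $G$ across $(-\alpha,\alpha)$ is $2\pi i$ up to sign, so $w_t$ is analytic and non-zero off $\pm[\alpha,\beta]$.

\begin{lem}\label{param}
The map $w_t$ takes $\partial\Delta_t$ homeomorphically onto $\U$. Its inverse $z_t$ has the Fourier series
\begin{equation}\label{zser}
z_t(\theta)=\frac12+\sum_{n\ge1}\big(\mu_n(T-t)e^{in\theta}+\mu_n(t)e^{-in\theta}\big).
\end{equation}
Moreover $z_t=\pi p_t+iv_t$ and $\partial_tp+\partial_\theta(pv)=0$.
\end{lem}
\begin{proof}
The function $\log|w_t|=\xi(t-\lambda)$ is negative in $\Delta_t$ and vanishes on the boundary. Its gradient is non-zero there, except at the corners $\pm i\eta_t$. So $\arg w_t$ increases strictly along $\partial\Delta_t$. We have
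$$\frac{w_t'(z)}{w_t(z)}=t+\int_0^1\Big(\frac1{z-r}-\frac1{z+r}\Big)du ,$$
so the total increase is $2\pi$. The same formula shows that the mean of $z_t$ is $\int_0^1r\,du=1/2$. For $n\ne0$, integrate by parts, shrink the contour onto $[\alpha,\beta]$ and use \eqref{rho}, to obtain
$$\hat z_t(n)=\frac1{2\pi in}\oint w_t^{-n}\,dz=\frac1{n\pi}\int_\alpha^\beta e^{n(T/2-t)s}\sin(n\pi\rho(s))\,ds .$$
This is \eqref{zser}. By \eqref{mom}, its real part is $\pi p_t$. Since $\cH p_t=\sum_n\tau(x_t^n)\sin n\theta$, its imaginary part is $b_t+\cH p_t$. Finally, the $n$th coefficient of $z_t^2$ is
$$\frac1{2\pi in}\oint2z\,w_t^{-n}\,dz=-\frac2n\,\partial_t\hat z_t(n).$$
Thus $\partial_tz=\frac i2\partial_\theta(z^2)$, and the real part of this is the continuity equation.
\end{proof}

The series show that $p_{T-t}=p_t$ and $v_{T-t}=-v_t$, so the continuity equation holds also for $t>T/2$.

\subsection{Proof of Proposition \ref{P1}}
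Suppose first that $T>\pi^2$. The domains $\Delta_t$ are bounded, locally uniformly in $t>0$, so the same is true of $p_t$ and $v_t$. The bound for $p_t$ extends to $t=t_c,T/2,t_*$ by weak continuity. Since $b_t$ is odd, $\langle b_t,\nu_t\rangle=0$.

We claim that $\mu_n(t)$ decays exponentially in $n$, locally uniformly in $t\in[0,t_*)$. For $t<T/2$, this is clear from \eqref{mom}, because $\alpha>0$. For $t\in(T/2,t_*)$, it follows from \eqref{zser}, since $z_{T-t}(\theta)$ is analytic in $(t,\theta)$ by the implicit function theorem. For $t$ near $T/2$, substitute $2s^2=\alpha^2+\beta^2+(\beta^2-\alpha^2)\cos\phi$. By \eqref{rho}, the angle $\theta=\pi\rho(s)$ satisfies
$$d\theta/d\phi=\pi P(s^2)/(2s)>0.$$
Hence the inverse $\psi$ of $\pi\rho$ extends to an even periodic analytic function, and
$$\mu_n(t)=-\frac1{2\pi in}\int_{-\pi}^\pi e^{in\theta+n(t-T/2)\psi(\theta)}\psi'(\theta)\,d\theta .$$
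A small upward shift of the contour proves the claim. This gives the regularity in (b) on $[0,t_*)$, and the regularity in (d). The positivity in (d) holds because $\Delta_t$ decreases with $t$ and stays away from the imaginary axis for $t>t_c$. Moreover $b_t=b_{T-t}-2v_{T-t}$ stays bounded as $t\uparrow t_*$.

Now let $t<t_c$. For $\eta>0$,
$$-iF_t(i\eta)=t\eta+\int_0^12\arctan(r/\eta)\,du .$$
This function has derivative $t-\lambda(0,\eta)$, tends to $\pi$ as $\eta\to0$, and is at most $t\eta+1/\eta$. Write $\theta_t$ for its minimum, attained at $\eta_t$. By Lemma \ref{param}, the support of $\nu_t$ is $[-\theta_t,\theta_t]$. We have $\theta_t\le2\sqrt t$, which completes (a), since $2\sqrt{t_c}>\pi$. As $\lambda(0,\cdot)$ is Lipschitz,
$$\pi-\theta_t=\int_0^{\eta_t}(\lambda(0,\eta)-t)\,d\eta\ge c(t_c-t)^2 .$$

The map $F_t$ takes the boundary of $\{\xi>0,\ \lambda<t\}$ monotonically onto the imaginary axis, and $F_t(z)=tz+O(1/z)$. By the argument principle, it maps this domain conformally onto the right half-plane. The function $F_t^{-1}(\omega)-\omega/t$ vanishes at infinity, and its real part at $\omega=i\theta$ is $\pi p_t(\theta)1_{|\theta|\le\theta_t}$. So it equals $\int(\omega-i\phi)^{-1}\nu_t(d\phi)$. On taking imaginary parts, we find
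$$v_t(\theta)=\frac\theta t-\mathrm{PV}\int\frac{\nu_t(d\phi)}{\theta-\phi},\qquad|\theta|\le\theta_t .$$
Since $b_{T-t}=-v_t-\cH p_t$, this is \eqref{bgap} at time $T-t$. So (c) holds, with $\theta_{T-t}=\theta_t$.

For $t>t_*$, replace $b_t$ by the product of \eqref{bgap} with a smooth cut-off, equal to $1$ on $[-\theta_t,\theta_t]$ and supported in $|\theta|\le(\pi+\theta_t)/2$. Since $p_t$ is bounded, the supremum of the new function is $O(\log(1/(t-t_*)))$ as $t\downarrow t_*$. This completes (b).

Finally, let $T\le\pi^2$. For the semicircle law of variance $a=t(T-t)/T$, we have $\mathrm{PV}\int(\theta-\phi)^{-1}\nu_t(d\phi)=\theta/(2a)$ on the support. So \eqref{bgap} gives $v_t(\theta)=\theta\dot a/(2a)$, which is the velocity of the dilation. The remaining assertions follow from $\theta_t=2\sqrt a$, using the same cut-off. \qed

\section{The limit equation}\label{limit}
For random matrices, write $\|a\|_2^2=\E\tr(a^*a)$. Let $\nu^N_t$ be the empirical eigenvalue distribution of $x^N_t$.

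\subsection{The holonomy field as a diffusion}
Let $Q_s$ be the heat kernel of $\frac12\Delta$ on $U(N)$. Define Hermitian matrices $D_s(u)$ and $b_t^N$ by
$$\frac d{d\varepsilon}\Big|_{\varepsilon=0}\log Q_s(ue^{i\varepsilon X})=N\Tr(D_s(u)X)\quad(X=X^*),\qquad b^N_t=D_{T-t}(x^N_t).$$
Fix $0=y_0<\dots<y_m=1$ and consider the sector holonomies $g_j(t)=h^N(t,y_j)h^N(t,y_{j-1})^{-1}$. Apply the defining formula of the Yang--Mills measure to a grid of meridians and parallels. It shows that, up to any time $t<T$, the law of $(g_j)$ has density $Q_{T-t}(x^N_t)/Q_T(1)$ with respect to that of independent Brownian motions with speeds $y_j-y_{j-1}$.

Under the latter law, $dg_j=g_j(i\,dZ_j-\frac12(y_j-y_{j-1})dt)$ for Hermitian Brownian motions $Z_j$. Since $h^N(t,y_j)=g_j\cdots g_1$, the martingale part of $h^N(t,y_j)^{-1}dh^N(t,y_j)$ is
$$i\sum_{l\le j}h^N(t,y_{l-1})^{-1}\,dZ_l\,h^N(t,y_{l-1}).$$
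The terms of this sum are again independent Hermitian Brownian motions. Hence, by Girsanov's theorem, under the Yang--Mills measure,
\begin{equation}\label{sdeN}
dh^N(t,y)=h^N(t,y)\Big(i\,dW^N(t,y)+y\big(ib^N_t-\tfrac12\big)dt\Big).
\end{equation}
Here $W^N$ is a Hermitian Brownian sheet, with $\E\tr W^N(t,y)^2=ty$, whose increments in $t$ are independent of the past.

\subsection{Convergence of the drift}
\begin{lem}\label{mono}
We have $b^N_t=f^N_t(x^N_t)$, for a random periodic function $f^N_t$ which is bounded by $\pi/(T-t)$ and has variation at most $4\pi/(T-t)$ over a period. Moreover, for all $t<T$, $\int_0^t\tr b^N_s\,ds\to0$ in probability.
\end{lem}
\begin{proof}
The group $U(N)$ has non-negative sectional curvature and parallel Ricci tensor. So Hamilton's inequality \cite{H} applies: the Hessian of $\log Q_s$ is at least $-1/s$ times the metric. Let $u=\operatorname{diag}(e^{i\theta_j})$. By equivariance, $D_s(u)$ is diagonal, with entries $d_j$ which agree for equal eigenvalues.

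Suppose that $X$ is real and diagonal, and that $ue^{iX}$ is conjugate to $u$. Then $\log Q_s(ue^{i\varepsilon X})$ takes the same value at $\varepsilon=0$ and $\varepsilon=1$, and its second derivative is at least $-N\Tr(X^2)/s$. Hence
$$\Tr(D_s(u)X)\le\Tr(X^2)/(2s).$$
The choices $X=\pm2\pi E_{jj}$ and $X=(\theta_l-\theta_j)(E_{jj}-E_{ll})$ give
$$|d_j|\le\pi/s,\qquad(\theta_l-\theta_j)(d_l-d_j)\ge-(\theta_l-\theta_j)^2/s,$$
for all real determinations of the angles. So the periodic linear interpolation $f$ of the points $(\theta_j,d_j)$ is bounded by $\pi/s$, and $f(\theta)+\theta/s$ is non-decreasing. The first assertion follows.

The continuous argument of $\det x^N_t$ is $\zeta_t=\Tr W^N(t,1)+\int_0^t\Tr b^N_s\,ds$, and the first term has variance $t$. So it suffices to show that $\zeta_t$ is tight. Under Wiener measure, $x^N_t=e^{i\zeta_t/N}x'_t$, where $\zeta$ is a standard real Brownian motion and $x'$ is an independent Brownian motion in $SU(N)$. Write $\gamma_s$ and $Q'_s$ for their heat kernels. Then
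$$Q_s(e^{i\zeta/N}u')=2\pi\sum_{n\in\Z}\gamma_s(\zeta+2\pi n)\,Q'_s(e^{-2\pi in/N}u').$$
Since $Q'_T\le Q'_T(1)$, we obtain, under Wiener measure,
$$\frac{\E\big(Q_{T-t}(x^N_t)\mid\zeta_t\big)}{Q_T(1)}\le\frac1{\gamma_T(0)}\sum_{n\in\Z}\gamma_{T-t}(\zeta_t+2\pi n).$$
So the Yang--Mills law of $\zeta_t$ has a density with respect to a fixed Gaussian law which is bounded uniformly in $N$.
\end{proof}

In particular, by \eqref{sdeN}, $\|h^N(t,y)-h^N(s,y)\|_2\le C|t-s|^{1/2}$ on compact subsets of $[0,T)$, uniformly in $N$.

\begin{lem}\label{drift}
For all $t<T$, we have $\big\|\int_0^t(b^N_s-b_s(x^N_s))\,ds\big\|_2\to0$.
\end{lem}
\begin{proof}
By Lemma \ref{mono} and Proposition \ref{P1}(b), we may replace $[0,t]$ by a compact interval $I\subset(0,T)\setminus\{t_*\}$. On $I$, the functions $e_s=f^N_s-b_s$ have supremum and variation at most a constant $C_0$. We first show that, for all continuous $\chi$ and all intervals $I'\subset I$,
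\begin{equation}\label{weak}
\int_{I'}\langle\chi e_s,\nu^N_s\rangle\,ds\to0\quad\text{in probability}.
\end{equation}
By It\^o's formula, the drift of $\tr((x^N_s)^n)$ is the trace of \eqref{itomon}, with $x^N,f^N,\tr$ in place of $x,b,\tau$. Its martingale part has variance $O(N^{-2})$. Also $\nu^N_s\to\nu_s$ by \eqref{conv}. On comparing with Proposition \ref{P1}(a), we obtain \eqref{weak} for $\chi=e^{in\theta}$ with $n\ne0$. The case $n=0$ follows from the second assertion of Lemma \ref{mono}, and the general case by approximation.

Let $\chi_1,\dots,\chi_m$ be a continuous partition of unity, supported on equally spaced arcs of length $4\pi/m$. Set
$$\bar c_j(s)=\frac{\langle\chi_je_s,\nu^N_s\rangle}{\langle\chi_j,\nu^N_s\rangle},\qquad c_j(s)=\frac{\langle\chi_je_s,\nu^N_s\rangle}{m^{-2}+\langle\chi_j,\nu_s\rangle},$$
with $0/0=0$. The oscillations of $e_s$ over these arcs sum to at most $2C_0$, so
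$$\Big\langle\Big|e_s-\sum_j\bar c_j\chi_j\Big|,\nu^N_s\Big\rangle\le2C_0\max_j\langle\chi_j,\nu^N_s\rangle .$$
Also $|c_j-\bar c_j|\langle\chi_j,\nu^N_s\rangle\le C_0m^{-2}+o(1)$ in probability, as $N\to\infty$. Since $p_s$ is bounded, it follows that
$$\limsup_{N\to\infty}\E\int_I\tr\Big|e_s(x^N_s)-\sum_jc_j(s)\chi_j(x^N_s)\Big|\,ds\le\frac Cm .$$

For fixed $m$, the functions $c_j$ are bounded and, by \eqref{weak}, their integrals over subintervals tend to $0$ in probability. The maps $s\mapsto\chi_j(x^N_s)$ are equicontinuous for $\|\cdot\|_2$. So $\|\int_Ic_j(s)\chi_j(x^N_s)\,ds\|_2\to0$. On letting $m\to\infty$, we get $\E\tr|\int_Ie_s(x^N_s)\,ds|\to0$. These matrices are bounded in operator norm, so the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{P2}}\label{pf2}
For a finite linear combination $R$ of loops, write $R^N$ for the corresponding combination of the matrices $H^N_l$, and $R$ also for its image in $A_\Sigma$. Write $a^N\leadsto a$ if there are such combinations $R_j$ with
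$$R_j\to a\text{ in }L^2(\tau),\qquad\lim_{j\to\infty}\limsup_{N\to\infty}\|a^N-R^N_j\|_2=0.$$
By \eqref{conv}, this relation preserves traces and $L^2$-norms in the limit. It is stable under linear combinations, adjoints, $L^2$-approximations uniform in $N$, Lipschitz functions of self-adjoint elements, and products of uniformly bounded sequences.

By \eqref{sdeN},
\begin{equation}\label{Wform}
W^N(t,y)=-i\int_0^th^N(s,y)^{-1}dh^N(s,y)-y\int_0^tb^N_s\,ds-\frac{iyt}2 .
\end{equation}
The first integral is approximated by its Riemann sums, uniformly in $N$, and the second is controlled by Lemma \ref{drift}. Hence $W^N(t,y)\leadsto W(t,y)$ for some $W(t,y)\in L^2(M_t)$. Truncating the spectrum of $W^N(t,y)$ at $\pm3\sqrt{ty}$ changes it by $o(1)$ in $L^2$, so $W(t,y)$ is bounded.

Gaussian unitary matrices are asymptotically free from any independent bounded family which converges in distribution \cite{V}. So $W$ is a free Brownian sheet. Equation \eqref{sde} follows from \eqref{sdeN}, again by Riemann sums and Lemma \ref{drift}. The process $x^N$ solves an equation with smooth coefficients driven by $W^N(\cdot,1)$, so it is independent of the Gaussian field $W^N(t,y)-yW^N(t,1)$. Hence $W^\perp$ is free from $x$.

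By Subsection \ref{calc}, the limit form of \eqref{Wform} holds with Riemann sums converging in norm. This proves the assertion about the increments of $S$, and shows that $W(t,y)\in C^*(h)$. Conversely, given $x$ and $W$, equation \eqref{sde} is linear. So $C^*(h)=C^*(x,W^\perp)$, which is a reduced free product because $\tau$ is faithful.

It remains to show that $C^*(h)=A_\Sigma$. By Proposition \ref{P1}(a), a simple loop bounding area $a$, joined to $o$ by any path, has holonomy within $2\sqrt a$ of $1$ in norm. We use L\'evy's extension theorem \cite[Theorem 3.3.1]{L1}, as was done for the plane in \cite{CDG}. It states that a multiplicative function on piecewise geodesic paths, with values in a complete group with bi-invariant metric, which satisfies such a bound, extends continuously to paths of finite length. The extension agrees with $H$, since both are continuous in $L^2$.

So $A_\Sigma$ is generated by piecewise geodesic loops, which we may suppose to avoid the poles except at their ends. Any short geodesic arc away from the poles forms a simple loop of arbitrarily small area with some path of meridian and parallel segments, running just to its left. Replacing the arc by this path changes the holonomy arbitrarily little in norm. The holonomy of a loop made of such segments is a word in the $h(t,y)$. \qed

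The same proof applies to the plane, in polar coordinates, with $T=\infty$ and $b=0$. The bound $2\sqrt a$ is then due to Biane \cite{B}. We obtain $A_{\mathbb R^2}=C^*(W)\cong\cS$. Similarly, the loops in an open round disc generate $\LF$ as a von Neumann algebra.

\section{The algebras of the sphere}\label{alg}
\subsection{The strong solution}\label{strong}
Let $s<t<t_*$. Given an adapted norm-continuous unitary process $u$ on $[s,t]$, let $\Gamma(u)$ solve the linear equation
$$d\Gamma=\Gamma\big(i\,dS+(ib_r(u_r)-\tfrac12)dr\big),\qquad\Gamma_s=x_s .$$
For two such processes, It\^o's formula gives
$$d\big(\Gamma(u)\Gamma(u')^*\big)=i\,\Gamma(u)\big(b_r(u_r)-b_r(u'_r)\big)\Gamma(u')^*\,dr .$$
Hence $\Gamma(u)$ is unitary. By Proposition \ref{P1}(b), $\sum_n|n\hat b_r(n)|$ is bounded on $[s,t]$, so
$$\|\Gamma(u)_r-\Gamma(u')_r\|\le C\int_s^r\|u_{r'}-u'_{r'}\|\,dr'.$$
Thus $\Gamma$ has a unique fixed point, which is $x$, and the iterates of the constant process $x_s$ converge to it in norm. So
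\begin{equation}\label{gen}
x_t\in C^*(x_s,\,S_r-S_s:s\le r\le t).
\end{equation}
If $t_*<T$, this extends to $t=t_*$ by norm continuity. Together with Proposition \ref{P2}, this proves the first assertion of Proposition \ref{P3}, and Theorem \ref{constr}(a). For $T<\pi^2$, it also proves the second assertion, with $(V,V')=(S,S')$.

\subsection{A moving frame and the proof of Proposition \ref{P3}}
Let $T\ge\pi^2$. For $t\in(t_*,T)$, set $\Theta_t=-i\Log x_t$. For $|u|<2\pi$, define
$$J(u)=\frac1{4\sin^2(u/2)}-\frac1{u^2},\qquad\kappa=\sqrt J,\qquad\sigma(u)=\frac{ue^{iu/2}}{2\sin(u/2)} .$$
These functions are smooth, with $J>0$ and $|\sigma|^2=1+u^2J$. Set
$$j_t(\theta)=\int J(\theta-\phi)\,\nu_t(d\phi),\qquad n_t(\theta)=\int(\theta-\phi)J(\theta-\phi)\,\nu_t(d\phi).$$

For a smooth function $m(u)$, write $m\#dS$ for the differential with symbol $m(\theta-\phi)$. On compact subintervals of $(t_*,T)$, the spectrum of $\Theta_t$ stays in a compact subset of $(-\pi,\pi)$. There, each symbol is an absolutely convergent double Fourier series, so Subsection \ref{calc} applies. The differential is self-adjoint if $m(-u)=\overline{m(u)}$. If $\mathsf e_t$ is the spectral resolution of $\Theta_t$, the It\^o rule becomes
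\begin{equation}\label{rule}
(m\#dS)\,a\,(m'\#dS)=\int m(\Theta_t-\phi)\,m'(\phi-\Theta_t)\,\tau(a\,\mathsf e_t(d\phi))\,dt .
\end{equation}

Apply \eqref{ito} with $f(\theta)=\theta$ near the spectrum. Use \eqref{bgap} and the identity $(\sin u-u)/(4\sin^2(u/2))=k(u)-uJ(u)$, to obtain
$$d\Theta=\sigma\#dS-\Big(\frac\Theta{T-t}+n_t(\Theta)\Big)dt .$$
We now mix in the second Brownian motion $S'$. Define
\begin{equation}\label{mix}
\begin{pmatrix}d\tilde B\\d\tilde B'\end{pmatrix}=
\begin{pmatrix}1/\bar\sigma&iu\kappa/|\sigma|\\iu\kappa/\bar\sigma&1/|\sigma|\end{pmatrix}\#\begin{pmatrix}dS\\dS'\end{pmatrix}.
\end{equation}
The matrix is unitary, and its entries satisfy $m(-u)=\overline{m(u)}$. By \eqref{rule} and the free L\'evy theorem, $(\tilde B,\tilde B')$ is a free Brownian motion. Moreover
$$\sigma\#dS=d\tilde B-(iu\kappa)\#d\tilde B'.$$
Set $dZ=\kappa\#d\tilde B'$. Then $i(\Theta\,dZ-dZ\,\Theta)=(iu\kappa)\#d\tilde B'$ and, by \eqref{rule},
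\begin{equation}\label{brackets}
\begin{gathered}
dZ\,dZ=j_t(\Theta)\,dt,\qquad dZ\,\Theta\,dZ=(\Theta j_t(\Theta)-n_t(\Theta))\,dt,\\
dZ\,d\Theta=-d\Theta\,dZ=in_t(\Theta)\,dt .
\end{gathered}
\end{equation}

For $t_*<s\le t$, let $U_{s,t}$ be the unitary solution of
$$dU=\big(i\,dZ-\tfrac12j_t(\Theta)\,dt\big)U,\qquad U_{s,s}=1 .$$
On taking traces, we find
$$\|U_{s,t}-1\|_2^2\le\int_s^t\langle j_r,\nu_r\rangle\,dr.$$
Now $J(u)\le C(2\pi-|u|)^{-2}$ and $p_r$ is bounded near $t_*$. So, by Proposition \ref{P1}(c), $\langle j_r,\nu_r\rangle=O(\log(1/(r-t_*)))$ as $r\downarrow t_*$, which is integrable. Since $U_{s',t}=U_{s,t}U_{s',s}$, the limit $U_t=\lim_{s\downarrow t_*}U_{s,t}$ exists in $L^2$. It is unitary and adapted, it solves the same equation, and $U_t\to1$ in $L^2$ as $t\downarrow t_*$.

Set
$$Y=U^*\Theta U,\qquad dB=U^*d\tilde B\,U,\qquad dB'=U^*d\tilde B'\,U .$$
Then $(B,B')$ is again a free Brownian motion. Its increments extend by norm continuity to the initial time $t_*$. By It\^o's formula and \eqref{brackets},
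\begin{align*}
U\,dY\,U^*&=d\Theta+i(\Theta\,dZ-dZ\,\Theta)-\Theta j_t(\Theta)\,dt+dZ\,\Theta\,dZ+i\,d\Theta\,dZ-i\,dZ\,d\Theta\\
&=d\tilde B-\frac\Theta{T-t}\,dt .
\end{align*}
All the singular terms have cancelled, and $dY=dB-Y\,dt/(T-t)$. Since $\nu_{t_*}$ has no atoms, $Y_t\to-i\Log x_{t_*}$ in $L^2$ as $t\downarrow t_*$. Hence
$$Y_t=\frac{T-t}{T-t_*}\,(-i\Log x_{t_*})+(T-t)\int_{t_*}^t\frac{dB_r}{T-r}.$$

Let $\mathcal N$ be the von Neumann algebra generated by $x_{t_*}$ and the increments of $(B,B')$. We have just shown that $Y_t\in\mathcal N$. For $s>t_*$, the process $\hat U_t=U_s^*U_t$ solves the linear equation
$$d\hat U=\hat U\big(i\kappa\#dB'-\tfrac12j_t(Y)\,dt\big),\qquad\hat U_s=1,$$
where the symbol now acts through $Y$. So $U_s^*U_t\in\mathcal N$ and, on letting $s\downarrow t_*$, $U_t\in\mathcal N$. Therefore $x_t=U_te^{iY_t}U_t^*\in\mathcal N$. On inverting \eqref{mix}, we see that the increments of $S'$ after $t_*$ lie in $\mathcal N$ too. Conversely, $(B,B')$ was constructed from $x$ and the increments of $S'$ after time $t_*$.

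Let $(V,V')$ have the increments of $(S,S')$ before $t_*$, and those of $(B,B')$ afterwards. Together with \eqref{gen}, the last paragraph proves Proposition \ref{P3}. \qed

\subsection{Proof of Proposition \ref{P4}}
By Proposition \ref{P1}(d), $x_{T/2}$ has full spectrum. Write $\mathsf E$ for the conditional expectation onto $W^*(x_{T/2})$. The law of the Brownian loop is invariant under $t\mapsto T-t$, so it suffices to treat $A_-$. Since $x$ is norm-continuous and $\mathsf E$ is a contraction, we may suppose that $a\in C^*(x_r:r\le s)$ for some $s\in(t_c,T/2)$.

For $t\in[s,T/2]$, the functional $f\mapsto\tau(af(x_t))$ has a density $q_t$ with $|q_t|\le\|a\|p_t$, and $\mathsf E(a)=q_{T/2}/p_{T/2}$. Let $\Lambda$ be the Fourier multiplier $|n|$. Then
$$\cL_tf=v_tf'-\pi\Lambda(p_tf)+\pi(\Lambda p_t)f.$$
So, by \eqref{ito}, $q$ is a weak solution of
$$\partial_tq=-\pi p\,\Lambda q-\partial_\theta(vq)+\pi(\Lambda p)\,q .$$
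By Proposition \ref{P1}, the coefficients are smooth in $\theta$, uniformly in $t\in[s,T/2]$, and $p$ is bounded below. The equation is therefore parabolic of order one.

Let $I_\varepsilon$ be a Friedrichs mollifier. The commutator of $(1+\Lambda)^\ell I_\varepsilon$ with the operator on the right is bounded from $H^\ell$ to $L^2$, uniformly in $\varepsilon$. So G\r{a}rding's inequality gives
$$\frac d{dt}\|I_\varepsilon q\|^2_{H^\ell}\le-c\|I_\varepsilon q\|^2_{H^{\ell+1/2}}+C\|q\|^2_{H^\ell}.$$
We know that $q$ is bounded in $L^2$. Apply this estimate with $\ell=0,\frac12,1$, on successively shorter intervals ending at $T/2$. It gives $q_{T/2}\in H^1$, so $\mathsf E(a)$ is continuous. \qed

\subsection{Proof of the main theorems for the sphere}
\begin{proof}[Proof of Theorem \ref{constr}]
Only the freeness in (b) remains. The increments of $(V,V')$ after $T/2$ generate an algebra $\mathcal Q$ which is free from $M_{T/2}$. Hence $M_{T/2}$ and $W^*(x_{T/2},\mathcal Q)$ are free over $W^*(x_{T/2})$. By Proposition \ref{P3}, the second algebra contains $x_t$ for all $t\ge T/2$.
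\end{proof}

\begin{proof}[Proof of Theorem \ref{factor} for $g=0$]
By Proposition \ref{P2}, $A_\Sigma\cong(C^*(x)*\cS)*\cS$. Both free factors contain Haar unitaries, so $A_\Sigma$ is simple with a unique trace, by Avitzour's theorem \cite{A}. The algebra of $W^\perp$ is generated by $S'$ and an infinite semicircular family free from $S'$. So, by Proposition \ref{P3} with $s=0$,
$$M_\Sigma\cong W^*(x,S')*\LF=W^*(V,V')*\LF\cong\LF.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{kth} for the plane and the sphere]
We use the exact sequence of Fima and Germain \cite{FG}. For the reduced free product $A$ of separable unital algebras $A_1,A_2$ over $A_0$, with faithful conditional expectations, it reads
$$\cdots\to K_i(A_0)\to K_i(A_1)\oplus K_i(A_2)\to K_i(A)\to K_{i-1}(A_0)\to\cdots.$$
Take first $A_0=\C$. Since $\cS$ is an inductive limit of free products of copies of $C[-2,2]$, we get $K_0(\cS)=\Z[1]$ and $K_1(\cS)=0$. It follows in the same way that $K_i(A_\Sigma)\cong K_i(C^*(x))$.

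The plane was treated in Subsection \ref{pf2}. For $T<\pi^2$, Proposition \ref{P3} gives $C^*(x)=C^*(S)$, so $A_\Sigma\cong\cS$.

For $T>\pi^2$, Proposition \ref{P3} and time reversal give $A_\pm\cong\cS$. By Theorem \ref{constr}(b) and Proposition \ref{P4}, $C^*(x)$ is the reduced free product of $A_-$ and $A_+$ over $C(\U)$. The map $K_0(C(\U))=\Z\to\Z\oplus\Z$ is injective with cokernel $\Z$. Hence $K_1(C^*(x))=0$, and there is an exact sequence
$$0\to\Z\to K_0(C^*(x))\to K_1(C(\U))\to0 .$$
Since $K_1(C(\U))\cong\Z$, we obtain $K_0(C^*(x))\cong\Z^2$.
\end{proof}

The new generator of $K_0$ is mapped to the class of the equatorial holonomy $x_{T/2}$. This unitary is joined to $1$ through each hemisphere, but not within the algebra which it generates.

\section{Surfaces of positive genus}\label{genus}
Let $g\ge1$ and $\Gamma=\pi_1(\Sigma)$. The contractible loops generate the algebras $\tilde A\cong\cS$ and $\tilde M$ of the planar master field on the universal cover $\tilde\Sigma$.

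Recall from \cite{L2,CDG} that loops in two Jordan domains with disjoint interiors, based at a common boundary point, have free holonomies. Hence, if the base point lies on a complete geodesic $L$ of $\tilde\Sigma$, then
\begin{equation}\label{line}
\tilde M=M^+*M^-,
\end{equation}
where $M^\pm$ are generated by the loops in the two closed sides of $L$. These algebras do generate $\tilde M$, because a piecewise geodesic loop can be cut along $L$ into finitely many such loops.

\subsection{Factoriality and $K$-theory}
Choose a loop in each class $\gamma\in\Gamma$. Its holonomy implements an automorphism $\alpha_\gamma$ of $\tilde A$ and of $\tilde M$. Since $\tau$ is faithful and vanishes on non-contractible loops, $A_\Sigma$ is the reduced crossed product of $\tilde A$ by this twisted action.

We show that $\alpha_\gamma$ is outer on $\tilde M$ for $\gamma\ne1$. Choose a small simple loop and a geodesic $L$ which separates it from its translate by $\gamma$. After a change of base point, the loop gives a unitary $u\in M^+$ such that $\alpha_\gamma(u)$ is conjugate in $\tilde M$ to an element of $M^-$. If $\alpha_\gamma$ were inner, then $z^*uz\in M^-$ for some unitary $z\in\tilde M$. But $u$ has an absolutely continuous law, so $u^n\to0$ weakly. In the free product \eqref{line}, this implies $\|\mathsf E_{M^-}(z^*u^nz)\|_2\to0$, as one checks by approximating $z$ by sums of reduced words. This is a contradiction.

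Now $\tilde A$ is simple with a unique trace. By a theorem of B\'edos \cite{Be}, these properties pass to reduced twisted crossed products by actions which are outer on the weak closure. So $A_\Sigma$ is simple with a unique trace, and hence $M_\Sigma$ is a factor. It is finite and infinite-dimensional, so of type $\mathrm{II}_1$.

By the stabilization theorem of Packer and Raeburn \cite{PR}, $A_\Sigma$ is stably isomorphic to an untwisted reduced crossed product of the stabilization of $\tilde A$. The group $\Gamma$ satisfies the Baum--Connes conjecture with coefficients \cite{HK}. So there is a spectral sequence \cite{K}
$$H_p(\Sigma;K_q(\tilde A))\Longrightarrow K_{p+q}(A_\Sigma).$$
Here $K_0(\tilde A)=\Z[1]$, with trivial action, and $K_1(\tilde A)=0$. As $\Sigma$ is two-dimensional, all differentials vanish. Hence $K_0(A_\Sigma)\cong H_0\oplus H_2\cong\Z^2$ and $K_1(A_\Sigma)\cong H_1\cong\Z^{2g}$. This completes the proof of Theorem \ref{kth}.

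\subsection{Identification of the factor in genus at least two}
Let $g\ge2$. Split $\Sigma$ along a simple closed geodesic $\delta$ into a one-holed torus $\Sigma_1$ and a surface $\Sigma_2$. Take $o$ on $\delta$ and set $d=H_\delta$. Let $M^{(j)}$ be the algebra generated by the loops in $\Sigma_j$.

We use the following consequence of \eqref{line}. Cut $\Sigma$ along $\delta$, or cut $\Sigma_j$ along disjoint geodesic arcs. The universal cover of that surface is a convex subset of $\tilde\Sigma$. It falls into convex regions $R_v$, indexed by the vertices of a tree, which we root at the base point. Choose paths $c_v$ from the base point to $R_v$, each extending the path of the parent of $v$, first within the parent region and then within $R_v$. Let $N_v$ be generated by the loops in $R_v$, joined to the base point by $c_v$.

Then \emph{the algebras $N_v$ are free}. To see this, take a leaf $v$ of a finite rooted subtree, and move the base point along $c_v$ to the cut which separates $R_v$ from its parent. By \eqref{line}, $N_v$ is free from the algebra generated by the others, and we conclude by induction.

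\begin{lem}\label{pieces}
We have $M^{(2)}\cong\LF$ and $M^{(1)}=W^*(d)*\mathcal R$, where $\mathcal R\cong\LF$.
\end{lem}
\begin{proof}
Cut $\Sigma_j$ along arcs into a convex polygon, and let $\mathcal P_j$ be the algebra of loops in this polygon. Its interior is diffeomorphic to a round disc by an area-preserving map. So $\mathcal P_j\cong\LF$, by Subsection \ref{pf2} and continuity.

For each arc, choose a loop which crosses that arc once and meets no other. These loops form a basis of the free group $\pi_1(\Sigma_j)$ and, together with $\mathcal P_j$, they generate $M^{(j)}$. Take the lifts of reduced words for the paths $c_v$. Then the conjugates of $\mathcal P_j$ by reduced words are free, and $\tau$ vanishes on non-contractible loops. So $M^{(j)}=L(\pi_1(\Sigma_j))*\mathcal P_j$, which proves the first assertion.

For $j=1$, by following $\delta$ past the four ends of the two arcs, we can write
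$$d=u_0\,a\,u_1\,b\,u_2\,a^{-1}u_3\,b^{-1}u_4,$$
where $a,b$ are the holonomies of the basis loops, suitably labelled and oriented, and the $u_i$ are unitaries in $\mathcal P_1$. Set
$$q=(u_0u_3)^{-1},\qquad q'=u_2^{-1}q,\qquad a'=u_0aq',\qquad b'=q'^{-1}u_1bq.$$
Then $a',b'$ are free Haar unitaries, free from $\mathcal P_1$, and they generate $M^{(1)}$ together with $\mathcal P_1$. Moreover $d=wu$, where $w=a'b'a'^{-1}b'^{-1}$ and $u=q'^{-1}u_1u_4\in\mathcal P_1$.

Shlyakhtenko's theorem \cite{Sh} states that the commutator of two free Haar unitaries is freely complemented: $W^*(a',b')=W^*(w)*W^*(w')$ for some Haar unitary $w'$. Set $\mathcal R=W^*(w')*\mathcal P_1$. Then $w$ is a Haar unitary free from $\mathcal R$, so the same is true of $d=wu$.
\end{proof}

\begin{lem}\label{amalg}
We have $M_\Sigma=M^{(1)}*_{W^*(d)}M^{(2)}$.
\end{lem}
\begin{proof}
The two algebras generate $M_\Sigma$. In $M^{(j)}$, the kernel of the conditional expectation onto $W^*(d)$ is densely spanned by elements of two types:
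\begin{enumerate}
\item[(i)] $H_l$, where $l$ is not homotopic to a power of $\delta$;
\item[(ii)] $(H_l-\Phi_\Sigma(l))d^n$, where $l$ is contractible.
\end{enumerate}
We must show that an alternating product of such elements has trace zero. Lift the corresponding concatenation to $\tilde\Sigma$, cut along the lifts of $\delta$. The successive pieces lie in regions $v_1,\dots,v_m$, which form a walk in the tree. The $i$th piece begins and ends on the same cut if and only if it has type (ii), so the walk backtracks only at such steps.

If the lift is not closed, the trace vanishes. Otherwise some piece has type (ii). Join the ends of each piece to the base point, first along their cuts and then along the paths $c_v$. Our product becomes a product of elements of the algebras $N_{v_i}$, which are centred at the steps of type (ii). Write each remaining factor as a scalar plus a centred element, and expand. Each resulting term contains a centred factor. Two consecutive centred factors lie in different algebras $N_v$, because the walk does not backtrack between them. So each term has trace zero.
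\end{proof}

By Lemmas \ref{pieces} and \ref{amalg}, $M_\Sigma=\mathcal R*M^{(2)}\cong\LF$. This completes the proof of Theorem \ref{factor}.

\begin{thebibliography}{99}
\bibitem{AS} M. Anshelevich and A. N. Sengupta. Quantum free Yang--Mills on the plane. \emph{J. Geom. Phys.}, 62:330--343, 2012.
\bibitem{A} D. Avitzour. Free products of $C^*$-algebras. \emph{Trans. Amer. Math. Soc.}, 271:423--435, 1982.
\bibitem{Be} E. B\'edos. On the uniqueness of the trace on some simple $C^*$-algebras. \emph{J. Operator Theory}, 30:149--160, 1993.
\bibitem{B} P. Biane. Segal--Bargmann transform, functional calculus on matrix spaces and the theory of semi-circular and circular systems. \emph{J. Funct. Anal.}, 144:232--286, 1997.
\bibitem{BCG} P. Biane, M. Capitaine and A. Guionnet. Large deviation bounds for matrix Brownian motion. \emph{Invent. Math.}, 152:433--459, 2003.
\bibitem{BS} P. Biane and R. Speicher. Stochastic calculus with respect to free Brownian motion and analysis on Wigner space. \emph{Probab. Theory Related Fields}, 112:373--409, 1998.
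\bibitem{CDG} G. C\'ebron, A. Dahlqvist and F. Gabriel. The generalized master fields. arXiv:1601.00214.
\bibitem{Da} Y. Dabrowski. Time reversal of free diffusions I. arXiv:1402.4774.
\bibitem{DGS} Y. Dabrowski, A. Guionnet and D. Shlyakhtenko. Free transport for convex potentials. \emph{New Zealand J. Math.}, 52:259--359, 2021.
\bibitem{D} A. Dahlqvist. Large $N$ limit of Wilson loops on orientable closed surfaces in the light of Koike--Schur--Weyl duality and spin networks. arXiv:2603.11374.
\bibitem{DL} A. Dahlqvist and T. Lemoine. Large $N$ limit of the Yang--Mills measure on compact surfaces II. \emph{Forum Math. Sigma}, 13, 2025.
\bibitem{DN} A. Dahlqvist and J. Norris. Yang--Mills measure and the master field on the sphere. arXiv:1703.10578.
\bibitem{DK} M. R. Douglas and V. A. Kazakov. Large $N$ phase transition in continuum QCD$_2$. \emph{Phys. Lett. B}, 319:219--230, 1993.
\bibitem{Dr} B. K. Driver. YM$_2$: continuum expectations, lattice convergence, and lassos. \emph{Comm. Math. Phys.}, 123:575--616, 1989.
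\bibitem{FG} P. Fima and E. Germain. The $KK$-theory of amalgamated free products. arXiv:1510.02418.
\bibitem{GM} D. J. Gross and A. Matytsin. Some properties of large-$N$ two-dimensional Yang--Mills theory. \emph{Nuclear Phys. B}, 437:541--584, 1995.
\bibitem{GKS} L. Gross, C. King and A. Sengupta. Two-dimensional Yang--Mills theory via stochastic differential equations. \emph{Ann. Physics}, 194:65--112, 1989.
\bibitem{G} A. Guionnet. First order asymptotics of matrix integrals; a rigorous approach towards the understanding of matrix models. \emph{Comm. Math. Phys.}, 244:527--569, 2004.
\bibitem{GS} A. Guionnet and D. Shlyakhtenko. Free monotone transport. \emph{Invent. Math.}, 197:613--661, 2014.
\bibitem{H} R. S. Hamilton. A matrix Harnack estimate for the heat equation. \emph{Comm. Anal. Geom.}, 1:113--126, 1993.
\bibitem{HK} N. Higson and G. Kasparov. $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space. \emph{Invent. Math.}, 144:23--74, 2001.
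\bibitem{J} D. Jekel. Conditional expectation, entropy, and transport for convex Gibbs laws in free probability. arXiv:1906.10051.
\bibitem{K} G. Kasparov. Equivariant $KK$-theory and the Novikov conjecture. \emph{Invent. Math.}, 91:147--201, 1988.
\bibitem{L1} T. L\'evy. Two-dimensional Markovian holonomy fields. \emph{Ast\'erisque}, 329, 2010.
\bibitem{L2} T. L\'evy. The master field on the plane. \emph{Ast\'erisque}, 388, 2017.
\bibitem{LW} K. Liechty and D. Wang. Nonintersecting Brownian motions on the unit circle. \emph{Ann. Probab.}, 44:1134--1211, 2016.
\bibitem{PR} J. A. Packer and I. Raeburn. Twisted crossed products of $C^*$-algebras. \emph{Math. Proc. Cambridge Philos. Soc.}, 106:293--311, 1989.
\bibitem{Sh} D. Shlyakhtenko. On the $\mathrm{II}_1$ factors of Fuchsian groups. arXiv:2609.11074.
\bibitem{Si} I. M. Singer. On the master field in two dimensions. In \emph{Functional analysis on the eve of the 21st century, Vol.~1}, pages 263--281. Birkh\"auser, 1995.
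\bibitem{V} D. Voiculescu. A strengthened asymptotic freeness result for random matrices with applications to free entropy. \emph{Internat. Math. Res. Notices}, 1998(1):41--63.
\end{thebibliography}
\end{document}
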